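\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\PGaL}{\mathrm{P\Gamma L}}

\begin{document}

\title[Hidden symmetries and isospectral drums]{Hidden Symmetries and Isospectral Drums:\\ Deformations, New Pairs and a Classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study planar drums glued from reflected copies of a tile. With mixed Dirichlet--Neumann conditions we obtain a continuous isospectral deformation of a slit rectangle, and arbitrarily large families of isospectral simple polygons. With pure Dirichlet or Neumann conditions we obtain a new infinite series of isospectral pairs, as well as isospectral rectangles with round holes. We also classify all transplantable pairs whose tiles are glued along a tree. They come either from the dihedral construction behind the new series or from the projective spaces with $7$, $13$ and $15$ points, and there are no triples.
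\end{abstract}

\maketitle

\section{Introduction}

Kac asked in 1966 whether the frequencies of a drum determine its shape \cite{Kac}. Two milestones led to the answer. Sunada turned the construction of isospectral manifolds into a problem about finite groups \cite{Sunada}, and Gordon, Webb and Wolpert carried his method to the plane \cite{GWW}. Buser, Conway, Doyle and Semmler then found seventeen families of pairs, all coming from the duality between the points and the hyperplanes of a finite projective space \cite{BCDS}. For smooth and for convex planar drums the question is still open.

Even among drums with corners, three basic matters have remained unsettled.

The first is whether projective duality is the only source of connected planar examples; see the survey \cite{GT}. The evidence for this consists of a computer search up to thirteen triangles \cite{OS}, and of a classification under the hypothesis that the group involved is $2$-transitive \cite{ST}.

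The second is how many drums can share a spectrum. If Dirichlet and Neumann conditions may be mixed, there are many more pairs \cite{JLNP,LPP,BPBS,Herbrich}. The constructions of \cite{LPP} give sets of four in the plane, and of $2^n$ in dimension $n$.

The third is whether a drum can change its shape continuously without changing its spectrum. Closed manifolds can do so from dimension four on \cite{GW,Schueth}. Parzanchevski and Band \cite{PB} obtained continuous families of isospectral quantum graphs by varying the basis of a representation, and proposed to look for billiards inside such continua.

We settle the first matter for all drums glued along a tree, and the other two for mixed boundary conditions.

\begin{itemize}
\item There is a second source of Dirichlet and Neumann isospectral planar pairs, in which the groups are solvable (theorems \ref{thm:pinwheel} and \ref{thm:rectangle}).
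\item For trees there is no third source. This holds for any number of tiles and of sides, with no hypothesis on the group. Moreover, no three noncongruent such drums are mutually transplantable (theorem \ref{thm:main}).
\item With mixed conditions, arbitrarily many simple polygons can share a spectrum (theorem \ref{thm:polygons}).
\item With mixed conditions, a simply connected planar drum with polygonal boundary can be deformed isospectrally (theorem \ref{thm:door}). We know of no earlier example of this kind.
\end{itemize}

All the examples rest on one observation. The spectrum of a glued drum is a union of parts, one for each irreducible constituent of a representation, and each part may have symmetries which the drum lacks.

Section \ref{sec:tiles} sets up the gluing, and section \ref{sec:algebra} presents the algebra and states the classification. Section \ref{sec:proof} proves it. The examples follow in sections \ref{sec:pure} and \ref{sec:mixed}, which can be read without section \ref{sec:proof}. We end with the questions that remain open.

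\section{Drums and tiles}\label{sec:tiles}

A \emph{drum} is a bounded connected open set $\Omega\subset\R^2$ with piecewise smooth boundary, slits being allowed. The boundary is divided into Dirichlet arcs and Neumann arcs. The spectrum of the drum is that of the form $\int|\nabla u|^2$ on the functions in $H^1(\Omega)$ which vanish on the Dirichlet arcs. Spectra are always counted with multiplicity.

A \emph{tile} is a bounded connected domain $T\subset\R^2$ with piecewise smooth Lipschitz boundary, together with disjoint open segments $w_1,\dots,w_r\subset\partial T$, called \emph{windows}. On the rest of $\partial T$ we fix either the Dirichlet or the Neumann condition. Put
\[
F=\langle s_1,\dots,s_r\mid s_1^2=\dots=s_r^2=1\rangle .
\]
We use the same letter for a window and its generator when convenient. For a finite-dimensional unitary representation $\rho$ of $F$ on $E$, let $\Spec(\rho)$ be the spectrum of $\int_T|\nabla u|^2$ on
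\begin{equation}\label{eq:form}
\{u\in H^1(T,E)\;:\;\rho(s_i)u=u\text{ on }w_i\text{ for all }i\}.
\end{equation}
In the Dirichlet case we also require $u=0$ on the rest of $\partial T$.

Let $\Sigma$ be a finite group of isometries of $T$ which permute the windows. Each $\sigma\in\Sigma$ permutes the generators of $F$, and so turns $\rho$ into a representation $\rho^\sigma$.

\begin{prop}\label{prop:spec}
$\Spec(\rho)$ depends only on the isomorphism class of $\rho$. Furthermore, $\Spec(\rho\oplus\rho')$ is the union of $\Spec(\rho)$ and $\Spec(\rho')$, and $\Spec(\rho^\sigma)=\Spec(\rho)$.
\end{prop}

\begin{proof}
Isomorphic unitary representations are unitarily equivalent. Composing $u$ with a constant unitary map, or with an isometry of $T$, preserves $\int|u|^2$ and $\int|\nabla u|^2$, and matches the spaces \eqref{eq:form}. For a direct sum the form splits.
\end{proof}

Suppose that every $\rho(s_i)$ is a signed permutation matrix, with $-1$ appearing only on the diagonal. Regard the coordinates of $u$ as functions on separate copies of $T$. An off-diagonal entry of $\rho(s_i)$ glues two copies along $w_i$. A diagonal entry $+1$ leaves a Neumann condition on $w_i$, and an entry $-1$ imposes a Dirichlet condition. Thus $\Spec(\rho)$ is the spectrum of the glued surface.

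A \emph{pattern} is a finite transitive $F$-set $X$. Its graph has vertex set $X$, and an edge labelled $s_i$ for each $2$-cycle of $s_i$. Let $r_i$ be the reflection in the line of $w_i$. We call $X$ \emph{planar} if there are isometries $h_x$ ($x\in X$) such that $h_{s_ix}=h_xr_i$ along every edge and the tiles $h_xT$ are disjoint. These tiles and the windows joining them form a planar domain $T[X]$. We fill in isolated boundary points, which does not affect the spectrum.

\section{Algebra}\label{sec:algebra}

Write $\C[X]$ for the permutation representation of a pattern.

\begin{defn}
Two patterns $X,X'$ are \emph{$\Sigma$-transplantable} if
\[
\bigoplus_{\sigma\in\Sigma}\C[X]^\sigma\cong\bigoplus_{\sigma\in\Sigma}\C[X']^\sigma .
\]
\end{defn}

For trivial $\Sigma$ this is transplantability in the usual sense \cite{Buser,Berard,BCDS}. In general it says that $\C[X]$ and $\C[X']$ induce the same representation of $F\rtimes\Sigma$, which is the criterion of \cite{PB}.

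\begin{prop}\label{prop:transplant}
If $X$ and $X'$ are planar and $\Sigma$-transplantable, then $T[X]$ and $T[X']$ have the same Dirichlet spectrum and the same Neumann spectrum.
\end{prop}

\begin{proof}
The Neumann spectrum of $T[X]$ is $\Spec(\C[X])$. For the Dirichlet spectrum we must change the diagonal entries $1$ to $-1$. The graph of $X$ is bipartite, since adjacent tiles have opposite orientations. Conjugating by the diagonal matrix $(\det h_x)$ therefore turns the changed representation into $\C[X]\otimes\varepsilon$, where $\varepsilon(s_i)=-1$ for all $i$. Now apply proposition \ref{prop:spec}, and divide all multiplicities by $|\Sigma|$.
\end{proof}

A pattern is a \emph{tree} if its graph is a tree, that is, if it has $|X|-1$ edges. The tiles of a tree can be laid down by successive reflections whatever the angles between the windows are, since no cycle has to close up.

A glued tree can itself serve as a tile. The windows of a tree $Z$ are the pairs $(z,s)$, where $s$ is a generator and $sz=z$. Fix $z_0\in Z$, and let $g_z\in F$ be the word which leads from $z_0$ to $z$ along the tree. By the Reidemeister--Schreier theorem, the stabilizer $K$ of $z_0$ is the free product of the groups of order two generated by
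\[
t_{z,s}=g_z^{-1}sg_z\qquad(sz=z).
\]
All our definitions therefore apply to $K$ with these generators. For a $K$-pattern $\Delta$, define the $F$-pattern $Z\circ\Delta=Z\times\Delta$ by
\[
s(z,\delta)=\begin{cases}(sz,\delta)&sz\ne z,\\ (z,t_{z,s}\delta)&sz=z.\end{cases}
\]
Then $\C[Z\circ\Delta]=\Ind_K^F\C[\Delta]$. Geometrically, we glue copies of $T[Z]$ according to $\Delta$.

Two kinds of trees have a natural dual.

\medskip
\noindent\textbf{Projective trees.} These are the trees on which $F$ acts as $\PSL_3(2)$, $\PSL_3(3)$ or $\PSL_4(2)$ acts on the $7$, $13$ or $15$ points of its projective space. The dual $\Delta^*$ is the set of hyperplanes, and $\C[\Delta^*]\cong\C[\Delta]$. This is the construction of \cite{BCDS}.

\medskip
\noindent\textbf{Paths.} Let $P_n(a,b)$ be the tree with $n$ points in a row, whose edges are labelled $a,b,a,\dots$. A \emph{path} is a tree of this form. Equivalently, it is a tree on which at most two generators act nontrivially. Its dual is $P_n(b,a)$, which is isomorphic to it when $n$ is odd. Let $\chi_a$ be the character which is $-1$ on $a$ and $+1$ on the other generators. Frobenius reciprocity in the dihedral group of order $4m$ gives
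\begin{equation}\label{eq:dihedral}
\C[P_{2m}(a,b)]\cong U_m\oplus\chi_a,\qquad \C[P_{2m}(b,a)]\cong U_m\oplus\chi_b .
\end{equation}
Here $U_m=U_m(a,b)$ is the sum of the trivial representation and all two-dimensional irreducible representations of that group. It is unchanged when $a$ and $b$ are interchanged.

If $a,b$ are windows of a tree $Z$, we write $Z_a=Z\circ P_2(a,b)$ for the double of $Z$ along $a$.

\begin{thm}\label{thm:main}
Two trees $X,X'$ are $\Sigma$-transplantable if and only if, after replacing $X'$ by $X'^\sigma$ for some $\sigma\in\Sigma$, one of the following holds.
\begin{enumerate}
\item $X\cong X'$.
\item $X\cong Z\circ\Delta$ and $X'\cong Z\circ\Delta^*$, where $Z$ is a tree and $\Delta$ is a projective tree.
\item $X\cong Z\circ P_{2m}(a,b)$ and $X'\cong Z\circ P_{2m}(b,a)$, where $Z$ is a tree, $m\ge2$, and the doubles $Z_a,Z_b$ are $\Sigma$-transplantable.
\end{enumerate}
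If $\Sigma$ is trivial, then (1) or (2) holds for every transplantable pair of trees. For any $\Sigma$, among three mutually $\Sigma$-transplantable trees there are two which are isomorphic up to $\Sigma$, and hence give congruent drums.
\end{thm}

\begin{rem*}
The doubles in (3) have at most half as many tiles as $X$. The theorem therefore describes all pairs recursively.
\end{rem*}

\section{Classifying the trees}\label{sec:proof}

\subsection{Intuition}

The representation of a tree has a distinguished irreducible constituent, and we show that this constituent alone almost determines the tree. A smallest block of imprimitivity gives a normal subgroup. Restricting the constituent to this subgroup reveals a quotient $Z$ of the tree, which any partner must share. Since a tree has few edges, the fibers over $Z$ are either small or paths, and they can then be compared directly.

\subsection{Preparations}

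In this section $X$ is a tree with $n$ points, $G$ is the permutation group which $F$ induces on it, and $c=s_r\cdots s_1$. The \emph{local group} of a block is the permutation group induced on it by its stabilizer. A block with more than one point is \emph{minimal} if its local group is primitive.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item[(a)] $c$ is an $n$-cycle. Hence, if there are blocks of size $d$, they are the orbits of $c^{n/d}$.
\item[(b)] Let $X\to Z$ be equivariant, and let $\Delta$ be the fiber over $z_0$. Then $Z$ and $\Delta$ are trees and $X\cong Z\circ\Delta$. Moreover, $c^{|Z|}$ is the product of the generators $t_{z,s}$ in a suitable order.
\item[(c)] $X$ has at most two automorphisms.
\item[(d)] A nontrivial transitive elementary abelian $p$-group which is normalized by a full cycle has order $p$ or $4$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The transpositions along the edges of a tree, multiplied in any order, give a full cycle.

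(b) Over each edge of $Z$ lies a perfect matching between two fibers, so a cycle in $Z$ would produce a cycle in $X$. Thus $Z$ is a tree, and the elements $g_z$ identify $X$ with $Z\circ\Delta$. This leaves $n-1-|\Delta|(|Z|-1)=|\Delta|-1$ edges for $\Delta$. Now apply the word $c^{|Z|}$ to $z_0$ letter by letter. Every pair $(z,s)$ is met exactly once, and it contributes the factor $g_{sz}^{-1}sg_z$. This factor is $t_{z,s}$ if $sz=z$, and is trivial otherwise.

(c) The automorphisms act freely on the vertices and preserve the center of the tree, which is a vertex or an edge.

(d) If the order is $p^k$, the cycle is an element of order $p^k$ in $\mathrm{AGL}_k(p)\le \mathrm{GL}_{k+1}(p)$. This forces $p^{k-1}<k+1$.
\end{proof}

When we pass to a fiber as in (b), the role of $c$ is always played by $c^{|Z|}$.

We use the following theorem, which rests on the classification of finite simple groups; see M\"uller \cite{Muller95}. Let a primitive group of degree $d>1$ be generated by permutations whose product is a $d$-cycle and whose indices sum to $d-1$. (The index of a permutation is $d$ minus the number of its cycles.) Then the group is cyclic or dihedral of prime degree, or $A_d$, or $S_d$, or one of the groups in the table below. To each of these we have added the possible numbers of $2$-cycles of an involution.
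\[
\begin{array}{lcc|lcc}
\text{group}&d&2\text{-cycles}&\text{group}&d&2\text{-cycles}\\\hline
\PGL_2(5)&6&2,3&M_{11}&11&4\\
\PSL_3(2)&7&2&\PSL_3(3)&13&4\\
\PGL_2(7)&8&3,4&\PSL_4(2)&15&4,6\\
\PGaL_2(8)&9&4&\PGaL_3(4)&21&7,8\\
\PGaL_2(9)&10&3,4,5&M_{23}&23&8\\
\PSL_2(11)&11&4&\PSL_5(2)&31&8,12
\end{array}
\]

\begin{lem}\label{lem:primitive}
A primitive tree with $d>1$ points is one of the following.
\begin{itemize}
\item A path with $d$ prime.
\item A tree with group $S_4$, whose nontrivial generators are three transpositions.
\item A tree with group $A_d$ or $S_d$, where $d\ge5$.
\item A projective tree.
\end{itemize}
In the last two cases the commutator subgroup $L$ is simple and $2$-transitive, and a $d$-cycle of the group generates its own centralizer in $\Aut L$.
\end{lem}

\begin{proof}
A tree which is not a path has at least three nontrivial generators, with $d-1$ edges in total. This settles $S_4$. It also excludes all the other groups of the table, except for $\PGaL_2(9)$ and $\PSL_5(2)$. In $\PGaL_2(9)$ the involutions with three $2$-cycles lie in the proper subgroup $\mathrm{P\Sigma L}_2(9)$. For $\PSL_5(2)$, note that $30$ is not divisible by $4$.

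The statement on centralizers is clear when $\Aut L=S_d$. An exceptional automorphism of $S_6$ changes the cycle type of a $6$-cycle. In the three projective groups a $d$-cycle is self-centralizing, $L$ has index two in $\Aut L$, and $\Aut L$ has no element of order $2d$ \cite{Atlas}.
\end{proof}

The next lemma collects the counts of edges.

\begin{lem}\label{lem:count}
\begin{enumerate}
\item[(a)] Let $C\le\langle c\rangle$ have order $q$, where $q$ is $4$ or an odd prime. If $C$ is normal in $G$, then $X$ is a path, and its two generators are those which invert $C$.
\item[(b)] If $G$ has a semiregular normal four-group whose orbits have local group $S_4$, then $n=4$.
\item[(c)] Let $X=X_1\times X_2$ with the diagonal action, where $X_1$ is not a path and $|X_2|>1$. Then $|X_2|=2$, and some generator fixes exactly one point of $X_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Each generator centralizes or inverts $C$. The number $k$ of inverting generators is even, because $c$ centralizes $C$.

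A $C$-orbit is a tree with $q-1$ edges, whose generators lie in the dihedral group of order $2q$. It must therefore be a path generated by two reflections. Hence the inverting generators fix exactly two $C$-orbits in total, and the other generators act trivially on each $C$-orbit which they fix. In particular $k\ge2$.

Let $e=n/q$. The inverting generators contribute $(ke-2)/2$ of the $e-1$ edges of $X/C$. So $k=2$, and the other generators act trivially on $X/C$, and therefore on $X$.

(b) Let $Q$ be the four-group and $e=n/4$. The map $G\to\Aut Q=S_3$ is onto. Since $c^e$ is a $4$-cycle on each orbit, $c$ has odd image. The number of generators with nontrivial image is thus odd and greater than one. Each of them acts nontrivially on any $Q$-orbit which it fixes. By lemma \ref{lem:primitive} they fix at most three orbits in total. Hence $(3e-3)/2\le e-1$, and $e=1$.

(c) Put $d=|X_1|$ and $e=|X_2|$. These are coprime, as $c$ is a full cycle. Let $s$ move $m_s$ points of $X_1$ and $m'_s$ points of $X_2$. It then moves $em_s+dm'_s-m_sm'_s$ points of $X$. Since all three patterns are trees,
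\[
\sum m_s=2(d-1),\qquad\sum m'_s=2(e-1),\qquad\sum m_sm'_s=2(d-1)(e-1).
\]
Suppose that $e$ is odd. Then $m'_s\le e-1$, so equality must hold whenever $m_s>0$. There are at least three such $s$, which contradicts the second sum.

So $d$ is odd, and in the same way $m_s=d-1$ whenever $m'_s>0$. Two such generators would exhaust the first sum and make $X_1$ a path. Hence there is only one, and $e=2$.
\end{proof}

\subsection{Method}

Every $n$-th root of unity is a simple eigenvalue of $c$ on $\C[X]$. Let $W(X)$ be the irreducible constituent in which $e^{2\pi i/n}$ occurs.

It is a faithful representation of $G$. Indeed, if the orbits of its kernel have size $d$, then its elements are constant on the orbits of $c^{n/d}$, which forces $d=1$. Also, restricting the eigenvector to a fiber shows that
\begin{equation}\label{eq:top}
W(Z\circ\Delta)\subseteq\Ind_K^F W(\Delta).
\end{equation}

\begin{prop}\label{prop:top}
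Let $X,X'$ be trees with $n$ points, and suppose that $W(X)\cong W(X')$. Then either $X\cong X'$, or $X\cong Z\circ\Delta$ and $X'\cong Z\circ\Delta^*$, where $\Delta$ is a projective tree or a path of even size at least $4$. Up to isomorphism, at most two trees with $n$ points have a given $W$.
\end{prop}

\begin{proof}
Write $W$ for the common constituent. As it is faithful, the same group $G$ acts faithfully on both trees. We use induction on $n$, and may assume that $n>2$.

We begin with an observation. Let $M\ne1$ be an elementary abelian normal $p$-subgroup whose orbits on both trees have size $p$. The characters of $M$ which occur in $W$ are nontrivial and conjugate to one another. Their kernels are exactly the stabilizers $M_x$ for $x\in X$, and equally the stabilizers $M_{x'}$ for $x'\in X'$. Thus
\begin{equation}\label{eq:quotient}
Z=\{M_x:x\in X\}=\{M_{x'}:x'\in X'\}
\end{equation}
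is a common quotient of $X$ and $X'$.

We now go through the minimal blocks allowed by lemma \ref{lem:primitive}.

\medskip
\noindent\emph{Case 1: $X$ has a minimal block which is a path of odd prime size $p$.}

The normal closure $M$ of $c^{n/p}$ acts on each block of size $p$ by rotations, so it is elementary abelian. By lemma \ref{lem:basic}(d), its orbits on $X'$ also have size $p$. Let $\Delta,\Delta'$ be the fibers over a point $M_x$ of \eqref{eq:quotient}. On both, $M$ acts through the cyclic group $M/M_x$, which is generated by $c^{n/p}$. By lemma \ref{lem:count}(a), both fibers are paths on the two generators which invert this group. So they are isomorphic or dual. Since $Z$ and $\Delta$ do not depend on $X'$, there are at most two possibilities for $X'$.

\medskip
\noindent\emph{Case 2: $X$ has a minimal block $O$ with local group $S_4$.}

Let $M$ and $N$ be the normal closures of $c^{n/2}$ and $c^{n/4}$. On each block of size $4$ they induce the normal four-group and $S_4$, respectively. In particular, $M$ is elementary abelian. Lemma \ref{lem:count}(b), applied to a fiber of the map $x\mapsto M_x$, shows that different blocks have different stabilizers $M_x$.

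The $M$-orbits on $X'$ have size $2$ or $4$. Size $2$ would make $c^{n/2}$ central in $G$, which it is not. So they are the orbits of $c^{n/4}$, and $N$ preserves each of them.

Take a character $\xi$ of $M$ which occurs in both $W$ and $\C[O]$, and an $M$-orbit $O'\subseteq X'$ such that $\xi$ occurs in $\C[O']$. The three $N$-conjugates of $\xi$ are then the nontrivial characters in $\C[O]$, and also those in $\C[O']$. Hence \eqref{eq:quotient} holds again, and $O,O'$ are the fibers over the same point.

These three characters occur in no other fiber, and their eigenspaces in $W$ span a representation of $K$. This representation is isomorphic to the nontrivial part of $\C[O]$, and also to that of $\C[O']$. So $O$ and $O'$ are faithful four-point actions of the same quotient $S_4$ of $K$. They are isomorphic, and $X\cong X'$.

\medskip
\noindent\emph{Case 3: $X$ has a minimal block of size $d$ with nonsolvable local group.}

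Let $L$ be as in lemma \ref{lem:primitive}. Let $M$ be the commutator subgroup of the kernel of the action on the blocks. This kernel contains $c^{n/d}$, so $M$ is a subdirect product of copies of $L$, one for each block. Since $L$ is nonabelian simple,
\begin{equation}\label{eq:socle}
M=L_1\times\dots\times L_t,\qquad L_i\cong L,
\end{equation}
and each block is moved by exactly one factor. The factors form a quotient $Z$ of $X$. The fiber $\Delta$ over $L_1$ is the support of $L_1$. Say that it consists of $e$ blocks.

The element $c^t$ permutes these blocks cyclically. It commutes with $c^{te}$, which is a $d$-cycle on each of them. By lemma \ref{lem:primitive}, it acts on $L_1$ as a power of $c^{te}$ does. Hence all the stabilizers $(L_1)_x$, $x\in\Delta$, are conjugate in $L_1$. They form a $K$-set $\Delta_1$ with $d$ points, and
\[
\Delta\cong\Delta_1\times\Delta_2,\qquad\Delta_2=\Delta/L_1 .
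\]
By lemma \ref{lem:count}(c) we have $e\le2$. If $\Delta_1$ is projective then $e=1$, because its involutions fix at least three points.

Let $V$ be the $(d-1)$-dimensional constituent of $\C[\Delta_1]$, and let $\chi$ be the character $W(\Delta_2)$. Then $W(\Delta)=V\otimes\chi$. Its $t$ conjugates are inequivalent irreducible representations of $M$, so \eqref{eq:top} is an equality. In particular $\dim W=t(d-1)$.

We claim that the $M$-orbits on $X'$ have size $d$ as well. If $e=1$, put $E=\C[X']$. If $e=2$, then $X$ has blocks of size two, so $z=c^{n/2}$ is central. In this case let $E$ be the $(-1)$-eigenspace of $z$ in $\C[X']$. Either way, $W$ has a complement of dimension $t$ in $E$.

The group $M$ is minimal normal in $G$ and contains $(\Z/2)^{2t}$, so it acts trivially on this complement. If $e=1$, it follows that $M$ has $t$ orbits on $X'$. If $e=2$, then $z$ moves some $M$-orbit, and therefore moves all of them, so there are $2t$ orbits. As $n=tde$, the claim follows.

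Some $M$-orbit in $X'$ thus affords $\mathbf 1\oplus V$. On it $L_1$ is $2$-transitive and the other factors are trivial. The analysis above therefore applies to $X'$, with the same $M$ and $Z$. It gives $X'\cong Z\circ(\Delta'_1\times\Delta'_2)$. Comparing the parts of $W$ on which $L_1$ acts nontrivially, we obtain $V\otimes\chi\cong V'\otimes\chi'$.

If $L=A_d$, its action on $d$ points is determined by its character, also for $d=6$. Hence $\Delta'_1\cong\Delta_1$. Schur's lemma then gives $\chi'=\chi$, so $X'\cong X$. In the projective case, $L$ has exactly two transitive actions of degree $d$, so $X'$ is $Z\circ\Delta$ or $Z\circ\Delta^*$.

\medskip
\noindent\emph{Case 4: all minimal blocks of $X$ and of $X'$ have size $2$.}

Now $z=c^{n/2}$ is central. Let $A$ and $A'$ be the kernels of the actions on $Y=X/\langle z\rangle$ and $Y'=X'/\langle z\rangle$. Both are elementary abelian $2$-groups containing $z$.

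Suppose first that $M=A\cap A'$ is larger than $\langle z\rangle$. Then the quotient \eqref{eq:quotient} has more than one point. Let $\Delta,\Delta'$ be the fibers over $M_x$. By \eqref{eq:top}, the subspace of $W$ fixed by $M_x$ is a nonzero subrepresentation of both $W(\Delta)$ and $W(\Delta')$. So $W(\Delta)\cong W(\Delta')$, and the induction hypothesis applies.

Suppose then that $A\cap A'=\langle z\rangle$. We shall show that $4\mid n$ and that $w=c^{n/4}$ generates a normal subgroup. By lemma \ref{lem:count}(a), $X$ and $X'$ are then paths on the same two generators, as required.

Assume that both $A$ and $A'$ are larger than $\langle z\rangle$. Then $A$ acts nontrivially on $Y'$, so its orbits on $X'$ have size $4$. Thus $Y'$ has blocks of size two, and $w$ is central modulo $A'$. By symmetry it is central modulo $A$, and hence modulo $\langle z\rangle=\langle w^2\rangle$. So $\langle w\rangle$ is normal.

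We may therefore assume that $A=\langle z\rangle$. Let $O$ be a minimal block of $Y$, of size $d$, and let $\Lambda\subseteq X$ be its preimage. If $d=2$, then $w$ is again central modulo $\langle z\rangle$. It remains to exclude the three other types of $O$. Since $\Lambda$ has $2(d-1)+1$ edges, exactly one of them joins a point $x$ to $zx$. We call it the \emph{middle edge}.

\smallskip
(i) \emph{$O$ is a path of odd prime size $p$.} As in case 1, $G/\langle z\rangle$ has a nontrivial normal $p$-subgroup. Since $z$ is central, so does $G$. Its orbits are blocks of odd size in $X$, contrary to the hypothesis of case 4.

\smallskip
(ii) \emph{$O$ has local group $S_4$.} Let $Q$ and $N$ be the normal closures of $w$ and $c^{n/8}$. As in case 2, $Q/\langle z\rangle$ is elementary abelian, and on each block of size $4$ in $Y$ these groups induce the four-group and $S_4$.

Let $Q_O$ be the pointwise stabilizer of $O$ in $Q$. It is normalized by $N$. It is abelian, since its commutators lie in $\langle z\rangle$ and act trivially on $\Lambda$.

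Suppose that $Q_O$ acts nontrivially on another block. Then it acts as the four-group there, and induces a regular abelian group of order $8$ on the preimage of that block. Through $N$, this group has an automorphism of order $3$, so it is elementary abelian. It is also normalized by the $8$-cycle $c^{n/8}$. This contradicts lemma \ref{lem:basic}(d).

So $Q/\langle z\rangle$ is semiregular on $Y$. Lemma \ref{lem:count}(b) gives $Y=O$, and hence $G/\langle z\rangle=S_4$. Three generators act on $Y$ as transpositions, and at least one of them does not label the middle edge. It moves only the four points above its transposition. Its product with a conjugate of disjoint support is an involution which lifts a double transposition. But $c^2$ is a lift of order $4$ of a double transposition. This is impossible, because all double transpositions are conjugate and the two lifts of an element have the same square.

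\smallskip
(iii) \emph{$O$ has nonsolvable local group.} Let $H$ be the local group of $\Lambda$, and let $D$ be the kernel of its action on $O$. The group $G/\langle z\rangle$ has a normal subgroup of the form \eqref{eq:socle}. Let $Q\trianglelefteq H$ be the group which its preimage induces on $\Lambda$.

The quotient $Q/\langle z\rangle$ is a product of copies of $L$, and it maps onto $L$ with a $2$-group as kernel. So $Q/\langle z\rangle\cong L$ and $Q\cap D=\langle z\rangle$. For $\delta\in D$, the map $q\mapsto[\delta,q]$ is thus a homomorphism from $L$ to $\langle z\rangle$, and is trivial. As $Q$ is transitive on $\Lambda$, the group $D$ is semiregular. Hence $D=\langle z\rangle$.

Next, $Q\cong\langle z\rangle\times L$. If $d$ is odd, this holds because $z$ is an odd permutation of $\Lambda$. If $d$ is even, then $L=A_d$, and a point stabilizer of $Q$ maps isomorphically onto $A_{d-1}$. So a double transposition lifts to an involution, whereas its lifts to the nonsplit double cover of $A_d$ have order $4$.

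If $L$ is $A_d$ or $\PSL_4(2)$, its point stabilizer on $O$ is $A_{d-1}$ or $2^3{:}\PSL_3(2)$. These have no subgroup of index two. So $L=[Q,Q]$ has two orbits on $\Lambda$, which are interchanged by $z$. They are blocks of $X$ containing no block of size two, a contradiction.

If $L$ is $\PSL_3(2)$ or $\PSL_3(3)$, then $H=\langle z\rangle\times L$, and $L$ has a single class of involutions. Consider the three generators which act nontrivially on $O$. Their traces on the $(-1)$-eigenspace of $z$ in $\C[\Lambda]$ agree up to sign. Each of them fixes $f$ points of $O$, where $f$ is $3$ or $5$. Its trace is $f-2$ if it labels the middle edge, and $f$ otherwise. So none of the three labels the middle edge. That edge therefore belongs to a generator which acts as an element of $D$, that is, as $z$. But $z$ has $d$ edges of this kind, a contradiction.

\medskip
This proves the first assertion. The second has been proved whenever one of the trees with the given $W$ falls under cases 1--3.

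Suppose that none does. Then every $X'\not\cong X$ arises by dualizing a block of $X$ which is a path. Its size is a power of two, for otherwise case 1 would apply. Such blocks through a given point are nested. Let $\Delta$ be the largest, and write $X=Z\circ\Delta$. Dualizing a path of size at least $4$ does not change the kernel of the action. So every $X'$ has the form $Z\circ\Delta'$, where the same two generators act nontrivially on $\Delta'$ as on $\Delta$. Hence $\Delta'$ is $\Delta$ or $\Delta^*$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Pairs of types (1) and (2) are transplantable. For two dual paths over $Z$, \eqref{eq:dihedral} gives the equality of virtual representations
\[
\C[Z\circ P_{2m}(a,b)]-\C[Z\circ P_{2m}(b,a)]=\C[Z_a]-\C[Z_b].
\]
So such a pair is $\Sigma$-transplantable exactly when $Z_a$ and $Z_b$ are.

Conversely, let $X,X'$ be $\Sigma$-transplantable. Then $|X|=|X'|$, and $W(X)$ occurs in $\C[X'^\sigma]$ for some $\sigma$. As $X'^\sigma$ is a tree, this constituent is $W(X'^\sigma)$. Proposition \ref{prop:top} now gives both the three types and the last assertion of the theorem.

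Finally, let $\Sigma$ be trivial. We show by induction on $|X|$ that (3) implies (1). By the induction hypothesis, the pair $Z_a,Z_b$ is of type (1) or (2). It is not of type (2). Otherwise, the support of $L_1$ in case 3 above would have odd size, yet it would be preserved by the fixed-point-free automorphism which interchanges the two halves of $Z_a$.

So $Z_a\cong Z_b$. The isomorphism respects the blocks of size two. It therefore induces an automorphism of $Z$, which carries the window $a$ to $b$. By lemma \ref{lem:basic}(c), this automorphism also carries $b$ to $a$. It thus lifts to an isomorphism $Z\circ P_{2m}(a,b)\cong Z\circ P_{2m}(b,a)$.
\end{proof}

\subsection{Remarks}

By Riemann's existence theorem, a tree is the branch data of a complex polynomial. In this language, transplantability is close to Davenport's problem on polynomials with equal value sets. The primitive case of that problem is known through the work of Fried, Feit and M\"uller; see \cite{Fried,Muller95,CC}. The work above lies in the imprimitive case. Kernels of actions on blocks are a standard tool for decomposable polynomials \cite{KN}, and lemma \ref{lem:count}(c) is a relative of Ritt's second theorem.

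The combination of a dihedral identity with a rotation, which we exploit next, has a counterpart in M\"uller's infinite series of Kronecker conjugate polynomials \cite{Muller97}.

\section{Examples of isospectral drums}\label{sec:pure}

We show that type (3) of theorem \ref{thm:main} produces noncongruent planar drums. The last paragraph of its proof tells us what is needed: a symmetry which takes $a$ to $b$ but does not take $b$ to $a$.

\subsection{Pinwheels}

Let $m\ge2$, and let $k>m$ be odd. Take a regular $k$-gon with a small smooth convex hole at its center. Choose the hole to be invariant under the rotations of the polygon, but not under its reflections. This is the tile $T$. Its windows are the $k$ sides, and $\Sigma$ is the group of rotations. Since $k$ is odd, there are two sides $a,b$ whose lines bound a wedge of angle $\pi/k$ containing $T$.

\begin{thm}\label{thm:pinwheel}
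The drums $T[P_{2m}(a,b)]$ and $T[P_{2m}(b,a)]$ are planar and noncongruent. They have the same Dirichlet spectrum and the same Neumann spectrum.
\end{thm}

\begin{proof}
The tiles lie in $2m<2k$ consecutive wedges, so they are disjoint. A rotation takes $\chi_a$ to $\chi_b$, so the two paths are $\Sigma$-transplantable by \eqref{eq:dihedral}. Proposition \ref{prop:transplant} gives the isospectrality.

The $k$-gon has a reflection which interchanges $a$ and $b$. The two drums can therefore be placed on the same $2m$ polygons, and then corresponding holes have opposite handedness. A congruence must preserve the centers of the holes, which are equally spaced along a circular arc. So it is the identity or the reflection in the middle window. Each drum is invariant under both, and the two drums are different sets.
\end{proof}

The smallest case, $k=3$ and $m=2$, has a simply connected version with four tiles. Traverse the boundary of a unit equilateral triangle counterclockwise. Cut off each corner, removing length $p=1/5$ from the outgoing side and $q=3/10$ from the incoming side. Let $T$ be the resulting hexagon, with its three long sides as windows. Then $T[P_4(a,b)]$ and $T[P_4(b,a)]$ are simple polygons, and they are isospectral by the same argument.

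Each of these polygons has exactly one run of four consecutive short sides. The endpoints of this run are at distance $\sqrt3\,p$ in one polygon and $\sqrt3\,q$ in the other, so the polygons are not congruent. The group $F\rtimes\Sigma$ acts here through a subgroup of the solvable group $D_4\wr\Z/3$, where $D_4$ has order $8$.

\subsection{Rectangles with holes}

The same idea works for patterns which are not trees. Let $B$ be a union of disjoint closed discs in the open unit square. Choose it to be invariant under the quarter-turn of the square, but not under its reflections. Four equal discs in general position will do. Let $\widetilde B$ be the orbit of $B$ under the reflections in the lines $x\in\Z$ and $y\in\Z$.

\begin{thm}\label{thm:rectangle}
Let $R=(0,2m)\times(0,2n)$, where $m\ne n$ are positive integers. The drums $R\setminus\widetilde B$ and $R\setminus(\widetilde B+(1,0))$ are noncongruent. They have the same Dirichlet spectrum and the same Neumann spectrum.
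\end{thm}

\begin{proof}
The tile is the square without $B$, and $\Sigma$ is generated by the quarter-turn. Call the right, left, upper and lower sides $a,a',b,b'$. The two patterns are $P_{2m}(a,a')\times P_{2n}(b,b')$ and $P_{2m}(a',a)\times P_{2n}(b,b')$. By \eqref{eq:dihedral}, their representations differ by
\[
(\chi_a-\chi_{a'})\otimes U_n(b,b')+(\chi_a\chi_b-\chi_{a'}\chi_b).
\]
The half-turn takes $\chi_a\otimes U_n$ to $\chi_{a'}\otimes U_n$, and a quarter-turn takes $\chi_a\chi_b$ to $\chi_b\chi_{a'}$. So proposition \ref{prop:transplant} applies.

A congruence would be a symmetry of $R$. As $m\neq n$, the symmetries of $R$ are generated by the reflections in $x=m$ and $y=n$. These preserve each of the two drums, and the drums are different sets.
\end{proof}

Apart from the four right angles of $R$, the boundaries of these drums are smooth.

\begin{rem*}
Proposition \ref{prop:spec} remains true when a $\Sigma$-invariant potential is added to the form, and such a potential can replace the holes. For example, put
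\[
v=\cos\pi x\cos3\pi y-\cos3\pi x\cos\pi y .
\]
The Schr\"odinger operators with potentials $v$ and $-v$ have the same Dirichlet spectrum on $(0,2)\times(0,4)$, although no symmetry of this rectangle takes $v$ to $-v$.
\end{rem*}

\section{Drums with mixed boundary conditions}\label{sec:mixed}

The matrices
\[
S=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix}
\]
are interchanged by conjugation with $(S+J)/\sqrt2$. For a tile with two windows $a$ and $b$ we therefore have
\begin{equation}\label{eq:swap}
\Spec(a\mapsto S,\ b\mapsto J)=\Spec(a\mapsto J,\ b\mapsto S).
\end{equation}
On the left is the double of the tile along $a$, with one copy of $b$ Neumann and the other Dirichlet. On the right the roles are exchanged. This identity is due to Levitin, Parnovski and Polterovich \cite{LPP}, and is explained in \cite{PB} by the two-dimensional representation of $D_4$.

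We apply it to a tile whose double along $b$ has many more symmetries than the tile itself. Moving $a$ by these symmetries does not change the right side of \eqref{eq:swap}, but it does change the shape on the left.

\subsection{Large families}

\begin{thm}\label{thm:polygons}
For every $N$ there are $N$ pairwise noncongruent simple polygons with the same spectrum, each having the Neumann condition on one side and the Dirichlet condition on all the others.
\end{thm}

\begin{proof}
We may assume that $N\ge2$. Cut a regular $4N$-gon of circumradius $1$ along a longest diagonal $b$. Let $T$ be one of the halves, and let $a_1,\dots,a_{2N}$ be its other sides, in order. For $1\le j\le N$, let $\Omega_j$ be the double of $T$ along $a_j$. It is a simple polygon, since $T$ is convex. Impose the Neumann condition on one of the two copies of $b$, and the Dirichlet condition elsewhere.

By \eqref{eq:swap}, $\Omega_j$ is isospectral to the regular $4N$-gon with the Neumann condition on the single side $a_j$. By rotation, the spectrum of the latter does not depend on $j$.

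The two copies of $b$ are the longest sides of $\Omega_j$. The distance between them is
\[
2\Big(\cos\frac{\pi}{4N}-\cos\frac{(2j-1)\pi}{4N}\Big),
\]
which increases strictly with $j$.
\end{proof}

\subsection{An isospectral deformation}

To pass from a finite family to a continuous one, we replace the regular polygon by a flat cylinder. The cylinder is not planar, but half of it is, and the drums are built from this half only.

Fix $h>0$ and $0<\delta<\ell$. For $0<t<\ell-\delta$ put
\[
\Omega_t=\big((0,\ell)\times(-h,h)\big)\setminus\big\{(x,0):x\notin(t,t+\delta)\big\}.
\]
This is a pair of rectangular rooms, joined by a door of width $\delta$ at position $t$ (figure \ref{fig:door}). Impose the Neumann condition on the two side walls $\{0,\ell\}\times(0,h)$ of the upper room, and the Dirichlet condition on all other walls.

\begin{figure}[h]
\centering
\setlength{\unitlength}{1pt}
\begin{picture}(280,62)
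\put(0,0){\line(1,0){120}}\put(0,60){\line(1,0){120}}
\put(0,0){\line(0,1){30}}\put(120,0){\line(0,1){30}}
\multiput(0,33)(0,4){7}{\circle*{1}}\multiput(120,33)(0,4){7}{\circle*{1}}
\put(0,30){\line(1,0){12}}\put(42,30){\line(1,0){78}}
\put(160,0){\line(1,0){120}}\put(160,60){\line(1,0){120}}
\put(160,0){\line(0,1){30}}\put(280,0){\line(0,1){30}}
\multiput(160,33)(0,4){7}{\circle*{1}}\multiput(280,33)(0,4){7}{\circle*{1}}
\put(160,30){\line(1,0){45}}\put(235,30){\line(1,0){45}}
\end{picture}
\caption{Two members of the isospectral family $\Omega_t$. The dotted walls carry the Neumann condition.}
\label{fig:door}
\end{figure}

\begin{thm}\label{thm:door}
The spectrum of $\Omega_t$ does not depend on $t$. The drums $\Omega_t$ are simply connected, and they are pairwise noncongruent for $0<t\le(\ell-\delta)/2$.
\end{thm}

\begin{proof}
This is \eqref{eq:swap}, with $a$ the door and $b$ the union of the two side walls. We write out the equivalence.

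Let $C$ be the cylinder $(\R/2\ell\Z)\times(0,h)$. To a function $u$ on $\Omega_t$ associate the function $v$ on $C$ given by
\[
v(\pm x,y)=\frac{u(x,y)\pm u(x,-y)}{\sqrt2}\qquad(0<x<\ell,\ 0<y<h).
\]
This map is unitary on $L^2$. The function $u$ is in $H^1$ of each room if and only if $v$ is in $H^1$ of each half of $C$, and then the total energies agree.

The conditions which define the form domain of $\Omega_t$ translate as follows.
\begin{itemize}
\item $u$ vanishes on the side walls of the lower room if and only if the traces of $v$ match along $x=0$ and $x=\ell$. This says that $v\in H^1(C)$.
\item $u$ vanishes on $y=\pm h$ if and only if $v$ vanishes on $y=h$.
\item Outside the door, both traces of $u$ at $(x,0)$ vanish if and only if $v(x,0)=v(-x,0)=0$.
\item In the door, the two traces of $u$ at $(x,0)$ agree if and only if $v(-x,0)=0$. No condition is imposed on $v(x,0)$.
\end{itemize}
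Thus $\Omega_t$ is isospectral to $C$, with the Neumann condition on the arc $(t,t+\delta)\times\{0\}$ and the Dirichlet condition on the rest of the boundary. Rotating $C$ shows that this spectrum is independent of $t$.

The two slits are attached to the outer boundary, so $\Omega_t$ is simply connected. For $t\le(\ell-\delta)/2$, the shorter slit has length $t$.
\end{proof}

\begin{rem*}
Theorems \ref{thm:polygons} and \ref{thm:door} use trees with only two tiles, so the bound of two drums in theorem \ref{thm:main} fails completely once signs are allowed. The decomposition \eqref{eq:dihedral} shows why. The representation in \eqref{eq:swap} is a constituent of $\C[P_4(a,b)]$. There it is accompanied by $\chi_a$, which does not share the symmetry of the cylinder.
\end{rem*}

\section{Summary and open questions}

Each irreducible constituent of a glued drum can be moved by a symmetry of its own. With pure boundary conditions, this freedom gives a second source of isospectral planar pairs. For trees it gives nothing further, and it never gives three drums. With mixed conditions the representation of a connected drum can be irreducible. A symmetry of that one constituent is then enough, and it yields arbitrarily large and even continuous families.

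The following questions are not answered by our results.
\begin{itemize}
\item Are there three noncongruent connected planar drums with the same Dirichlet spectrum? Theorem \ref{thm:main} does not cover patterns with cycles, nor isospectrality which has no transplantation behind it.
\item What are the transplantable pairs among all planar patterns? Theorem \ref{thm:rectangle} and the pair with $21$ tiles in \cite{BCDS} are examples with cycles.
\item Is there an isospectral deformation of planar drums with Lipschitz boundary? The slits in theorem \ref{thm:door} are what allows the door to slide.
\item The drums of theorem \ref{thm:rectangle} have four corners. Is there a Dirichlet isospectral pair with fewer?
\end{itemize}

\end{document}
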